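\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Periodic orbits in contracting Lorenz maps]{Periodic orbits in contracting Lorenz maps -- one-sided critical points and finiteness of attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martens and de Melo conjectured that a $C^2$ Lorenz map with exponent $\rho>1$ has only finitely many periodic homtervals. We prove this conjecture, and show that the number of cycles of such homtervals is locally bounded in the space of Lorenz maps. More generally, we consider piecewise $C^2$ interval maps with a non-flat critical point on each side of every singularity. We prove that the multipliers of their periodic orbits of large period exceed a constant greater than $1$. Nothing is assumed about the Schwarzian derivative or about wandering intervals. It follows that piecewise analytic maps of this kind have finitely many attractors. A $C^\infty$ example shows that the conjecture does not extend to $\rho=1$.
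\end{abstract}

\maketitle

\section{Introduction}

This paper is about \textit{contracting Lorenz maps}. Following \cite{MdM}, a $C^2$ Lorenz map of exponent $\rho$ is a map $f\colon I\setminus\{0\}\to I$, where $I=[x_-,x_+]$ and $x_-<0<x_+$, with two properties:
\begin{enumerate}
\item $f$ fixes $x_-$ and $x_+$, and is strictly increasing on $[x_-,0)$ and on $(0,x_+]$;
\item $f(x)=\varphi_\pm((x/x_\pm)^\rho)$ for $x$ between $0$ and $x_\pm$, where $\varphi_\pm$ are $C^2$ diffeomorphisms of $[0,1]$ onto their images.
\end{enumerate}
It is called contracting if $\rho>1$. Such maps describe geometric Lorenz flows in which the weak stable eigenvalue of the saddle dominates the unstable one \cite{Rov}. They may have attracting periodic orbits, and a basic question is how many. If the Schwarzian derivative is negative, Singer's argument \cite{Sin} allows at most two, and the attractors are well understood \cite{Bra,BPP1}. Without that assumption, the model answer is a theorem of Martens, de Melo and van Strien on maps with no discontinuity.

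\begin{thm}[{\cite[Theorem~B]{MMS}}]\label{thm:MMS}
Let $f$ be a $C^2$ interval map with non-flat critical points. There are $\kappa>0$ and $k_0$ such that $|Df^k(p)|\geq 1+\kappa$ for every periodic point $p$ of period $k\geq k_0$.
\end{thm}

A \textit{homterval} is the closure of a maximal nondegenerate interval whose points all have the same itinerary. It is \textit{periodic} if this itinerary is periodic. Every attracting periodic orbit lies in a cycle of periodic homtervals. A single homterval of a $C^\infty$ map can contain infinitely many attracting fixed points, so homtervals are the right objects to count. In 1996 Martens and de Melo proposed the following counterpart of Theorem~\ref{thm:MMS}.

\begin{conj}[{\cite[Conjecture~1.12]{MdM}}]\label{conj}
A $C^2$ Lorenz map with exponent $\rho>1$ has finitely many periodic homtervals.
\end{conj}

They noted that the proof in \cite{MMS} applies to Lorenz maps without wandering intervals, and that Conjecture~\ref{conj} would follow from a second conjecture describing all wandering intervals. Absence of wandering intervals has been proved for special classes, such as the infinitely renormalizable maps in \cite{MW}. As far as we know, the closest general result is due to Brand\~ao, Palis and Pinheiro. It controls all attractors except the periodic ones.

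\begin{thm}[{\cite{BPP2}}]\label{thm:BPP}
Let $f$ be a piecewise $C^2$ non-flat interval map. For Lebesgue almost every $x$, the set $\omega(x)$ is either a periodic orbit (possibly a one-sided orbit through a singular point) or one of finitely many non-periodic attractors.
\end{thm}

We prove Conjecture~\ref{conj} for a larger class of maps. Let $I$ be a compact interval and $\mathcal C$ a finite nonempty subset of its interior. We call $f\colon I\setminus\mathcal C\to I$ \textit{admissible} if it is $C^2$ with nonvanishing derivative, and has a non-flat critical point of some order $\rho>1$ on each side of each $c\in\mathcal C$, in the sense of \eqref{eq:nonflat} below. The two sides of $c$ may have different orders, limit values and orientations. Contracting Lorenz maps are admissible, and so are multimodal maps with asymmetric critical points. Periodic orbits are understood to avoid $\mathcal C$. The \textit{multiplier} of an orbit of period $k$ is $|Df^k(p)|$, where $p$ is any of its points.

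\begin{thm}\label{thm:main}
Let $f$ be admissible. There is $\kappa>0$, depending only on the number of points of $\mathcal C$ and on the critical orders, such that every periodic orbit of sufficiently large period has multiplier at least $1+\kappa$. Moreover, $f$ has finitely many periodic homtervals. In particular, Conjecture~\ref{conj} is true.
\end{thm}

Part of our argument resembles the way Cholewa and Oprocha \cite{CO} treat periodic orbits of expanding Lorenz maps. They split the discontinuity into two points with separate itineraries and take preimages one side at a time. The points of a periodic orbit nearest to the discontinuity then determine when an adjacent interval is cut. Here we count the cuts along a periodic orbit. The count replaces the symmetry around turning points, which is available for smooth maps but not here.

Three further ingredients are classical and appear in \cite{MMS,dMvS}: cross-ratio estimates, the choice of a shortest interval along an orbit, and the definite expansion of cross-ratios near a critical point. There, absence of wandering intervals makes the relevant intervals short, so that the errors are small. We avoid this step by two observations. First, the relative error at a marked point is controlled by the \textit{shorter} of the two sides of the interval; compare the $C^3$ estimates of Kozlovski \cite{Koz1}. Second, the shorter side of a suitable cylinder around a periodic point is small, with boundedly many exceptions, for a purely combinatorial reason.

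Section~\ref{sec:pre} sets up these tools. In Section~\ref{sec:MMS} we prove the bound on multipliers. Section~\ref{sec:conj} contains the proof of Conjecture~\ref{conj} and a version which is uniform under perturbation. In Section~\ref{sec:BPP} we complement Theorem~\ref{thm:BPP} by counting periodic attractors. The last section uses one of the basic renormalizations of \cite{CO} to show that exponent $1$ cannot be allowed.

\section{Preliminaries}\label{sec:pre}

The length of an interval $U$ is denoted by $|U|$. The period of a point or of a sequence is its least period.

\subsection{Branches and their ends}

Let $V_1,\dots,V_m$ be pairwise disjoint bounded open intervals, called \textit{branches}, of total length at most $\ell$. Let $f\colon V_1\cup\dots\cup V_m\to\mathbb R$ be $C^2$ with nonvanishing derivative. An \textit{end} is a pair $(V,c)$, where $V$ is a branch and $c\in\partial V$. A common endpoint of two branches thus gives two ends, like the points $c_-$ and $c_+$ in \cite{CO}.

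We call $f$ a \textit{branch system} if for every end $(V,c)$ we have
\begin{equation}\label{eq:nonflat}
f(x)=\varphi\bigl(\psi(x)^\rho\bigr)\qquad\text{for $x\in V$ near $c$.}
\end{equation}
Here $\rho\geq1$, $\psi$ is a $C^2$ diffeomorphism of a closed one-sided neighbourhood of $c$ onto an interval $[0,b]$ with $\psi(c)=0$, and $\varphi$ is a $C^2$ diffeomorphism of $[0,b^\rho]$ onto its image. The end is \textit{critical} if its \textit{order} $\rho$ exceeds $1$, and \textit{regular} otherwise. We fix $1<\rho_*\leq\rho^*$ such that all critical orders lie in $[\rho_*,\rho^*]$. Each restriction $f|_V$ extends to a strictly monotone $C^1$ map on $\overline V$.

\begin{rem}\label{rem:ext}
An admissible map becomes a branch system after a $C^2$ extension slightly beyond both endpoints of $I$. It then has two regular ends, both at a positive distance from $I$. We always regard admissible maps as extended in this way, but count only orbits and homtervals contained in $I$.
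\end{rem}

\subsection{Itineraries and periodic orbits}

The \textit{itinerary} of a point is the sequence of branches visited by its orbit. The points whose itineraries start with a given word of length $n$ form an open interval, possibly empty, on which $f^n$ is a diffeomorphism. We call it a \textit{cylinder} of depth $n$.

An end $(V,c)$ \textit{follows} an infinite sequence if all points of $V$ close enough to $c$ have this sequence as their itinerary. Each end follows at most one sequence. A periodic orbit is \textit{free} if no end follows the itinerary of any of its points.

For a point $p$ of period $k$, let $T(p)$ be the cylinder of depth $2k$ containing $p$, and put
$$
\mu(p)=\dist(p,\partial T(p)).
$$
The map $f^{2k}$ fixes $p$ and is increasing on $T(p)$.

\begin{lem}\label{lem:cyl}
Let $O$ be a periodic orbit of period $k$ and let $p\in O$.
\begin{enumerate}
\item\label{cyl:1} The itinerary of $p$ has period $k$ or $k/2$.
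\item\label{cyl:2} Any two of the cylinders $T(q)$, $q\in O$, are equal or disjoint. Each contains at most two points of $O$.
\item\label{cyl:3} If $O$ is free, then $f^{2k}(T(p))\supset T(p)$.
\end{enumerate}
\end{lem}
\begin{proof}
\eqref{cyl:1}: The period $k'$ of the itinerary divides $k$. The points with this itinerary form an interval, possibly degenerate, which $f^{k'}$ maps monotonically into itself. Hence $f^{2k'}(p)=p$.

\eqref{cyl:2}: Cylinders of the same depth are equal or disjoint. Points of $O$ in the same cylinder of depth $2k$ have the same itinerary, and by \eqref{cyl:1} there are at most two such points.

\eqref{cyl:3}: Let $S$ be a component of $T(p)\setminus\{p\}$. If $f^{2k}(S)\not\supset S$, then $f^{2k}(S)\subset S$, so all points of $S$ have the itinerary of $p$. The endpoint of $S$ other than $p$ is not in $T(p)$. Therefore, for some $i<2k$, the interval $f^i(S)$ shares an endpoint with the branch containing it. The corresponding end follows the itinerary of $f^i(p)$, so $O$ is not free.
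\end{proof}

The next lemma takes the place of the absence of wandering intervals.

\begin{lem}\label{lem:count}
For every $\eps>0$, the periodic points $p$ with $\mu(p)\geq\eps$ have at most $\ell/\eps$ different itineraries.
\end{lem}
\begin{proof}
Let $p,q$ be two such points, with periods $k\leq l$, and suppose that $|p-q|<\eps$. Then $p\in T(q)$, so their itineraries agree in the first $2l\geq k+l$ places. By the theorem of Fine and Wilf \cite{FW}, a $k$-periodic and an $l$-periodic sequence which agree in the first $k+l$ places are equal. Thus points with different itineraries have disjoint $\eps/2$-neighbourhoods. These neighbourhoods lie in the union of the branches, which gives the bound.
\end{proof}

\subsection{Distortion at a marked point}

For $x\in U=(a,b)$ and a diffeomorphism $h$ of $U$ with bounded image, put
$$
w(U,x)=\frac1{x-a}+\frac1{b-x},\qquad
E_h(U,x)=|Dh(x)|\,w(h(U),h(x))-w(U,x).
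$$
So $w$ is the density of the hyperbolic metric of $U$, and $E_h$ measures how much $h$ expands it. Directly from the definition,
\begin{equation}\label{eq:chain}
E_{g\circ h}(U,x)=E_h(U,x)+|Dh(x)|\,E_g(h(U),h(x))
\end{equation}
and
\begin{equation}\label{eq:Delta}
E_h(U,x)=\Delta_h(b)-\Delta_h(a),\quad\text{where}\quad
\Delta_h(y)=\frac{Dh(x)}{h(y)-h(x)}-\frac1{y-x}.
\end{equation}

\begin{lem}\label{lem:dist}
Let $f$ be a branch system. The following statements hold for all branches $V$, open intervals $U\subset V$ and points $x\in U$.
\begin{enumerate}
\item\label{dist:1} There is $C>0$ such that $E_f(U,x)\geq-C$. For every $\theta>0$ there is $r_\theta>0$ such that $E_f(U,x)\geq-\theta$ whenever $|U|\leq r_\theta$.
\item\label{dist:2} For every $\eta\in(0,1)$ there are $d_\eta>0$ and $\gamma>0$, with $\gamma$ depending only on $\eta$ and $\rho_*$, such that the following holds. If $(V,c)$ is a critical end, $d=|x-c|\leq d_\eta$, and both components of $U\setminus\{x\}$ have length at least $\eta d$, then $E_f(U,x)\geq\gamma/d$.
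\item\label{dist:3} There is $r_*>0$ such that every interval $L\subset V$ with endpoint $x$ and $|f(L)|\leq r_*$ satisfies $|f(L)|\geq|Df(x)|\,|L|/(2\rho^*)$.
\end{enumerate}
\end{lem}
\begin{proof}
We first consider two kinds of maps $h$. If $h$ is a $C^2$ diffeomorphism of a compact interval, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Delta_h(y)=-\frac{D^2h(\xi)}{2Dh(\xi')}
\end{equation}
for some $\xi,\xi'$ between $x$ and $y$. So $E_h(U,x)$ is bounded, and tends to $0$ uniformly as $|U|\to0$.

If $h(y)=y^\rho$ on $[0,\infty)$, then $\Delta_h(y)=G_\rho(y/x)/x$, where
$$
G_\rho(t)=\frac{\rho}{t^\rho-1}-\frac1{t-1}.
$$
This function extends smoothly to $t=1$, and for $t=e^{2u}\neq1$ we have
$$
DG_\rho(t)=\frac1{4t}\left(\frac1{\sinh^2u}-\frac{\rho^2}{\sinh^2(\rho u)}\right).
$$
The last expression vanishes for $\rho=1$ and is strictly increasing in $\rho$. In particular $E_h\geq0$.

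Choose $r_0>0$ such that \eqref{eq:nonflat} holds within distance $4r_0$ of every end. An interval $U\subset V$ with $|U|\leq2r_0$ lies either in one of these neighbourhoods or in a fixed compact subinterval of $V$. For an arbitrary $U$ put $U'=U\cap(x-r_0,x+r_0)$. The values $\Delta_f(y)$ with $y\in\overline V$ and $|y-x|\geq r_0$ are uniformly bounded. Hence \eqref{eq:Delta} gives
\begin{equation}\label{eq:trunc}
E_f(U,x)=E_f(U',x)+O(1).
\end{equation}

\eqref{dist:1}: Let $|U|\leq 2r_0$. Away from the ends we use \eqref{eq:taylor}. Near an end we apply \eqref{eq:chain} to the three factors in \eqref{eq:nonflat}. The power contributes a nonnegative term. Since $\psi^\rho$ has bounded derivative, the other two terms are bounded and tend to $0$ with $|U|$. Longer intervals are covered by \eqref{eq:trunc}.

\eqref{dist:2}: As $d\to0$ we have $\psi(x)=(1+o(1))|Dψ(x)|\,d$. For small $d$, the interval $\psi(U')$ contains both points $(1\pm\eta/2)\psi(x)$. Put
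$$
\gamma=\tfrac12\bigl(G_{\rho_*}(1+\eta/2)-G_{\rho_*}(1-\eta/2)\bigr)>0.
$$
The power contributes at least $(2\gamma+o(1))/d$ to $E_f(U',x)$. The other two terms and the error in \eqref{eq:trunc} are bounded, so the claim holds for small $d$.

\eqref{dist:3}: If $f(L)$ is short, then so is $L$. The distortion of a $C^2$ diffeomorphism of a compact interval is close to $1$ on short subintervals. For the power we have $|y^\rho-x^\rho|\geq x^{\rho-1}|y-x|$ for all $x>0$, $y\geq0$. Together these give $|f(L)|\geq(1-o(1))|Df(x)|\,|L|/\rho^*$ as $|f(L)|\to0$.
\end{proof}

\section{Results related to Theorem~\ref{thm:MMS}}\label{sec:MMS}

Let $f$ be a branch system and $O$ a free periodic orbit of period $k$. Put $n=2k$. We are going to pull two nested intervals back along $O$.

Choose $p_0\in O$ at which $\mu$ is smallest, and let $T_0=T(p_0)$. Denote the components of $T_0\setminus\{p_0\}$ by $L_0$ and $R_0$, so that $|L_0|=\mu(p_0)\leq|R_0|$. These letters do not refer to left and right. Let $L_0'\supset L_0$ be the open interval with endpoint $p_0$ and length $2\mu(p_0)$, and put $U_0=L_0'\cup T_0$.

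For $i=1,\dots,n$ let $p_i\in O$ satisfy $f(p_i)=p_{i-1}$, let $W_i$ be the branch containing $p_i$, and define
$$
T_i=W_i\cap f^{-1}(T_{i-1}),\qquad U_i=W_i\cap f^{-1}(U_{i-1}).
$$
Define $L_i$, $L_i'$ and $R_i$ in the same way. Then $p_i$ divides $T_i$ into $L_i$ and $R_i$, and divides $U_i$ into $L_i'\supset L_i$ and $R_i$. We call $i$ a \textit{cut} if $f(U_i)\neq U_{i-1}$.

\begin{lem}\label{lem:pull}
These intervals have the following properties.
\begin{enumerate}
\item\label{pull:1} $f(T_i)=T_{i-1}$ and $T_i\subset T(p_i)$ for $1\leq i\leq n$, and $T_n\subset U_n\subset T_0$.
\item\label{pull:2} $\sum_{i=1}^n|U_i|\leq10\ell$.
\item\label{pull:3} If $i$ is a cut, then $L_i'$ joins $p_i$ to an endpoint of $W_i$. There are at most $8m$ cuts.
\end{enumerate}
\end{lem}
\begin{proof}
\eqref{pull:1}: By Lemma~\ref{lem:cyl}\eqref{cyl:3}, $f^n$ maps some interval $T^*$ with $p_0\in T^*\subset T_0$ onto $T_0$. Since $f$ is injective on each branch, $T_i=f^{n-i}(T^*)$, and so $f(T_i)=T_{i-1}$. The points of $T_i$ share the first $i+n$ symbols of the itinerary of $p_i$. The points of $U_n$ share the first $n$ symbols of the itinerary of $p_n=p_0$. This gives the inclusions.

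\eqref{pull:2}: If $q\in O\setminus T_0$, then $T(q)$ is disjoint from $T_0$, so $\dist(q,T_0)\geq\mu(q)\geq\mu(p_0)$. Hence $U_0\cap O=T_0\cap O$, and this set has at most two points. The map $f^i$ sends $U_i\cap O$ injectively into it, so
\begin{equation}\label{eq:two}
\#(U_i\cap O)\leq2\qquad\text{for all }i.
\end{equation}
Thus if $y\in U_i$, then $p_i$ is either $y$ or one of the two points of $O$ nearest to $y$ on one of its sides. Each point of $O$ occurs twice among $p_1,\dots,p_n$. So $y$ lies in at most ten of the intervals $U_1,\dots,U_n$.

\eqref{pull:3}: We have $f(U_i)=U_{i-1}\cap f(W_i)$ and $T_{i-1}\subset f(W_i)$. At a cut, an endpoint of $f(W_i)$ therefore lies in $U_{i-1}\setminus T_{i-1}\subset L_{i-1}'$. The corresponding endpoint $c$ of $W_i$ is then an endpoint of $L_i'$. By \eqref{eq:two}, $p_i$ is one of the two points of $O\cap W_i$ nearest to $c$. So each of the $2m$ ends accounts for at most four cuts.
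\end{proof}

If the multiplier of $O$ is not much larger than $1$, the extra space $U_0\setminus T_0$ must almost disappear after $n$ steps. The next proof shows that this can happen only at a cut where $T_i$ comes close to an end. At a critical end, such a cut produces definite expansion.

\begin{thm}\label{thm:key}
Let $f$ be a branch system. There is $\kappa>0$, depending only on $m$, $\rho_*$ and $\rho^*$, and for every $r>0$ there is $\eps>0$, with the following property. Suppose that a periodic orbit $O$ satisfies:
\begin{enumerate}
\item $O$ is free;
\item $\mu(p)<\eps$ for every $p\in O$;
\item\label{key:3} every $p\in O$ is at distance at least $r$ from the regular ends of its branch.
\end{enumerate}
Then the multiplier of $O$ is at least $1+\kappa$.
\end{thm}
\begin{proof}
We begin with the constants. Put
$$
K=4\rho^*,\qquad \delta=\tfrac14K^{-8m},\qquad \eta=\frac{\delta}{3K},
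$$
take $\gamma$ from Lemma~\ref{lem:dist}\eqref{dist:2}, and let
$$
\kappa_0=\min\{\delta,3\eta\gamma\},\qquad 1+\kappa=(1-\kappa_0/4)^{-1/2},\qquad \theta=\frac{\kappa_0}{200\ell}.
$$
With the notation of Lemma~\ref{lem:dist}, choose $\eps>0$ so that
\begin{equation}\label{eq:eps}
\frac{10\ell C\eps}{r_\theta}\leq\frac{\kappa_0}{20},\qquad
\frac{3\eps}{\delta}\leq r_*,\qquad
\frac{\eps}{\eta}\leq\min\{d_\eta,r\}.
\end{equation}

Suppose that $O$ satisfies the assumptions but has multiplier $\lambda<1+\kappa$. For the intervals constructed above put
$$
t_i=\frac{\mu(p_0)}{|Df^i(p_i)|},\qquad A_i=t_i\,w(T_i,p_i),\qquad B_i=t_i\,w(U_i,p_i),
$$
and
$$
s_i=A_i-B_i=\frac{t_i}{|L_i|}-\frac{t_i}{|L_i'|}\geq0.
$$
Then $A_0\leq2$ and $s_0=1/2$. Since $t_{i-1}=t_i|Df(p_i)|$, we have
\begin{align}
A_{i-1}-A_i&=t_iE_f(T_i,p_i)\quad\text{for }1\leq i\leq n,\label{eq:A}\\
B_{i-1}-B_i&=t_iE_f(U_i,p_i)\quad\text{if $i$ is not a cut}.\label{eq:B}
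\end{align}
Moreover $t_n=\lambda^{-2}t_0$ and $U_n\subset T_0$, so
\begin{equation}\label{eq:close}
B_n\geq\lambda^{-2}A_0\geq A_0-\kappa_0/2.
\end{equation}

\textbf{Step 1.} We estimate the total error. Let $\sigma_i=\theta$ if $|U_i|\leq r_\theta$, and $\sigma_i=C$ otherwise. By Lemma~\ref{lem:dist}\eqref{dist:1}, both $E_f(T_i,p_i)$ and $E_f(U_i,p_i)$ are at least $-\sigma_i$.

Put $\mu_i=\min\{|L_i|,|R_i|\}$. Then $\mu_i\leq|U_i|$, and $\mu_i\leq\mu(p_i)<\eps$ by Lemma~\ref{lem:pull}\eqref{pull:1}. By Lemma~\ref{lem:pull}\eqref{pull:2}, at most $10\ell/r_\theta$ of the intervals $U_1,\dots,U_n$ are longer than $r_\theta$. Hence
$$
\sum_{i=1}^n\mu_i\sigma_i\leq10\ell\theta+\frac{10\ell C\eps}{r_\theta}\leq\frac{\kappa_0}{10}.
$$
We have $t_i\leq A_i\mu_i$, so \eqref{eq:A} gives $A_i(1-\mu_i\sigma_i)\leq A_{i-1}$. Therefore $A_i\leq A_0/(1-\kappa_0/10)$, and it follows that
\begin{equation}\label{eq:bounds}
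A_i\leq3,\qquad t_i\leq 3\mu_i<3\eps,\qquad \sum_{i=1}^nt_i\sigma_i\leq\frac{3\kappa_0}{10}.
\end{equation}
Define
$$
g_i=t_iE_f(T_i,p_i)+t_i\sigma_i\geq0.
$$
Summing \eqref{eq:A}, and using \eqref{eq:close} and \eqref{eq:bounds}, we obtain
\begin{equation}\label{eq:budget}
s_n+\sum_{i=1}^ng_i=A_0-B_n+\sum_{i=1}^nt_i\sigma_i<\kappa_0.
\end{equation}

\textbf{Step 2.} Let $\nu_i$ be the number of cuts among $1,\dots,i$. We claim that
\begin{equation}\label{eq:ind}
s_i+\sum_{j=1}^ig_j\geq\tfrac12K^{-\nu_i}\qquad\text{for }0\leq i\leq n.
\end{equation}
Since $\nu_i\leq8m$, the right-hand side is at least $2\delta$. For $i=n$ this contradicts \eqref{eq:budget}, so the claim implies the theorem.

The claim holds for $i=0$. Assume that it holds for $i-1$. By \eqref{eq:budget} we have $\sum_j g_j<\delta$, and so $s_{i-1}\geq\delta$.

If $i$ is not a cut, then \eqref{eq:A} and \eqref{eq:B} give
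$$
s_i-s_{i-1}=t_iE_f(U_i,p_i)-t_iE_f(T_i,p_i)\geq-g_i,
$$
and \eqref{eq:ind} follows.

Now let $i$ be a cut. Then $d=|L_i'|$ is the distance from $p_i$ to an endpoint $c$ of $W_i$. Since $t_{i-1}/|L_{i-1}|\geq s_{i-1}\geq\delta$, we have $|f(L_i)|=|L_{i-1}|\leq3\eps/\delta\leq r_*$. So Lemma~\ref{lem:dist}\eqref{dist:3} yields
\begin{equation}\label{eq:alpha}
\frac{t_i}{|L_i|}\geq\frac1{2\rho^*}\cdot\frac{t_{i-1}}{|L_{i-1}|}\geq\frac{2s_{i-1}}K\geq6\eta.
\end{equation}
There are two cases.

\textbf{Case 1.} $|L_i|\leq d/2$. Then $s_i\geq t_i/(2|L_i|)\geq s_{i-1}/K$. Since $\nu_i=\nu_{i-1}+1$ and all $g_j$ are nonnegative, \eqref{eq:ind} follows.

\textbf{Case 2.} $|L_i|>d/2$. Then \eqref{eq:alpha} gives $t_i>3\eta d$, and hence $d<\eps/\eta\leq\min\{d_\eta,r\}$. By assumption \eqref{key:3}, the end $(W_i,c)$ is critical. Furthermore
$$
|L_i|>\eta d\qquad\text{and}\qquad |R_i|\geq t_i/A_i\geq t_i/3>\eta d.
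$$
Thus Lemma~\ref{lem:dist}\eqref{dist:2} applies to $T_i$, and
$$
g_i\geq t_iE_f(T_i,p_i)\geq\gamma t_i/d>3\eta\gamma\geq\kappa_0.
$$
This contradicts \eqref{eq:budget}, so Case~2 does not occur. The induction is complete.
\end{proof}

Let $f$ be admissible. By Remark~\ref{rem:ext}, there is $r>0$ such that assumption \eqref{key:3} holds for all periodic orbits in $I$. Take the corresponding $\eps$. Call a periodic sequence \textit{exceptional} if one of its shifts is followed by an end, or is the itinerary of a periodic point $p$ with $\mu(p)\geq\eps$. By Lemma~\ref{lem:count}, the number of exceptional sequences, counted up to shift, is at most
\begin{equation}\label{eq:N}
N=2m+\ell/\eps.
\end{equation}

\begin{cor}\label{cor:mult}
If $f$ is admissible, then every periodic orbit with multiplier less than $1+\kappa$ has an exceptional itinerary. In particular, the periods of such orbits are bounded.
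\end{cor}
\begin{proof}
An orbit whose itinerary is not exceptional satisfies the assumptions of Theorem~\ref{thm:key}. There are finitely many exceptional sequences, so the second statement follows from Lemma~\ref{lem:cyl}\eqref{cyl:1}.
\end{proof}

This is the first part of Theorem~\ref{thm:main}. For smooth admissible maps it also gives a proof of Theorem~\ref{thm:MMS} which does not use the absence of wandering intervals.

\section{Results related to Conjecture~\ref{conj}}\label{sec:conj}

A homterval is determined by its itinerary. So a cycle of periodic homtervals corresponds to a periodic sequence, taken up to shift. The next statement completes the proof of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:hom}
An admissible map has at most $N$ cycles of periodic homtervals, where $N$ is given by \eqref{eq:N}.
\end{thm}
\begin{proof}
Let $H=[a,b]$ be a homterval whose itinerary has period $k$, and suppose that this itinerary is not exceptional. Then no interval $f^i((a,b))$ shares an endpoint with the branch containing it. Hence $a$ and $b$ have the same itinerary as the interior points, and $F=f^{2k}$ is an increasing $C^1$ map of $H$ into itself.

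We claim that $F$ has a fixed point $p\in H$ with $DF(p)\leq1$. If $a$ is not such a point, then $F(x)>x$ for all $x>a$ close to $a$. Since $F(b)\leq b$, there is a smallest fixed point $p$ in $(a,b]$, and it satisfies $DF(p)\leq1$.

The orbit of $p$ has multiplier at most $1$, and its itinerary is not exceptional. This contradicts Corollary~\ref{cor:mult}.
\end{proof}

The bound \eqref{eq:N} depends only on the geometry of the branches, so it survives perturbation. For maps without discontinuities, bounds of this type were studied by Kozlovski \cite{Koz2}. We call two Lorenz maps close if their numbers $x_\pm$ and $\rho$ are close, and their diffeomorphisms $\varphi_\pm$ are $C^2$-close.

\begin{thm}\label{thm:unif}
Every contracting $C^2$ Lorenz map has a neighbourhood on which the number of cycles of periodic homtervals is bounded. Consequently, this number is bounded on every compact family of such maps.
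\end{thm}
\begin{proof}
Extend $\varphi_\pm$ to a slightly larger interval $[0,1+\tau]$ by their Taylor polynomials of degree two at $1$. The extension is continuous in the $C^2$ topology. On a neighbourhood of the given map we can use the same $\tau$, $\ell$, $r$, $\rho_*$ and $\rho^*$, with $m=2$. This fixes $\eta$, $\gamma$, $\kappa_0$ and $\theta$ in the proof of Theorem~\ref{thm:key}. By \eqref{eq:eps}, it remains to choose $C$, $r_\theta$, $d_\eta$ and $r_*$ uniformly for these values of $\theta$ and $\eta$.

On a whole branch we have $f=\varphi\circ h$, where $\varphi=\varphi_\pm$ and $h(x)=(x/x_\pm)^\rho$. By \eqref{eq:chain},
$$
E_f(U,x)=E_h(U,x)+|Dh(x)|\,E_\varphi(h(U),h(x)).
$$
The first term is nonnegative, and it is at least $2\gamma/d$ in the situation of Lemma~\ref{lem:dist}\eqref{dist:2}. The derivative $Dh$ is uniformly bounded. By \eqref{eq:taylor}, a $C^2$-small change of $\varphi$ changes $E_\varphi$ by a uniformly small amount. So $C$, $r_\theta$ and $d_\eta$ can be chosen uniformly on a smaller neighbourhood.

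Finally, $|D\varphi|$ is uniformly bounded below and $|D^2\varphi|$ is uniformly bounded above. Hence the distortion of $\varphi$ on $h(L)$ is at most $2$ whenever $|f(L)|$ is below a uniform constant $r_*$. Theorem~\ref{thm:hom} now gives the same $N$ on the whole neighbourhood.
\end{proof}

\section{Results related to Theorem~\ref{thm:BPP}}\label{sec:BPP}

To pass from homtervals to orbits, one has to exclude accumulation of orbits of the same period.

\begin{thm}\label{thm:fin}
Let $f$ be admissible. Assume that $f$ is real analytic on $I\setminus\mathcal C$, or that no periodic orbit has multiplier $1$. Then only finitely many periodic orbits have multiplier at most $1$.
\end{thm}
\begin{proof}
Suppose that there are infinitely many. Their periods are bounded by Corollary~\ref{cor:mult}. So for some $n$, the map $f^n$ has infinitely many fixed points in the intersection $Z$ of $I$ with one cylinder of depth $n$.

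The restriction $f^n|_Z$ extends to a $C^1$ map $F$ on $\overline Z$. The set $\overline Z\setminus Z$ is nonempty, because $Z$ is a relatively open proper subinterval of $I$. At its points $DF=0$, since their one-sided orbits meet $\mathcal C$ before time $n$.

Let $z\in\overline Z$ be an accumulation point of the fixed points. Then $F(z)=z$ and $DF(z)=1$. Hence $z\in Z$, and the orbit of $z$ has multiplier $1$. This contradicts the second assumption. Under the first, $F$ is the identity on $Z$, which is impossible because $DF$ vanishes at a point of $\overline Z$.
\end{proof}

In \cite{BPP2}, non-flatness means \eqref{eq:nonflat} with an affine map $\varphi$. We adopt this convention in the next statement.

\begin{cor}
Under the assumptions of Theorem~\ref{thm:fin}, there are finitely many compact sets such that, for Lebesgue almost every $x\in I$, the set $\omega(x)$ is one of them.
\end{cor}
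\begin{proof}
By Theorem~\ref{thm:BPP} we only need to consider periodic limit sets. There are at most $2\,\#\mathcal C$ one-sided periodic orbits through $\mathcal C$. By Theorem~\ref{thm:fin}, finitely many other orbits have multiplier at most $1$. The orbits with multiplier greater than $1$ are countably many, and each attracts only its countably many preimages.
\end{proof}

\section{Basic renormalizations and exponent one}

Critical ends were needed only in Case~2 of the proof of Theorem~\ref{thm:key}. The following example shows that this use is essential. It is a nested period-doubling construction of a familiar kind. Each step has the form $g\mapsto(g^2,g^2)$, which is one of the three basic renormalizations of \cite{CO}.

\begin{exmp}
There is a $C^\infty$ Lorenz map of exponent $1$ on $[-1,1]$ with an attracting periodic orbit of period $2^{k+1}$ for every $k\geq0$. In particular, it has infinitely many periodic homtervals.
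\end{exmp}
\begin{proof}
Put $a_0=1/4$. Let $f_0$ be a $C^\infty$ function on $[0,1]$ with $Df_0>0$, $f_0(1)=1$ and $f_0(x)=x-a_0$ on $[0,2a_0]$. Fix a $C^\infty$ function $\chi\colon[0,\infty)\to[-1,1]$ such that
$$
\chi=1\text{ on }[0,\tfrac14],\qquad \chi=0\text{ on }[\tfrac34,\infty),\qquad \chi(\tfrac12)=0,\qquad D\chi(\tfrac12)>0.
$$
Choose $0<a_{k+1}\leq a_k/8$ inductively, so small that $\chi_k(x)=a_{k+1}\chi(x/a_k)$ has $C^{k+1}$ norm at most $2^{-k-2}$. Define an odd map $f$ by
$$
f(x)=f_0(x)-\sum_{k\geq0}\chi_k(x)\qquad\text{for }x\in(0,1].
$$
The series converges on $[0,1]$ with all derivatives. Its sum is supported in $[0,a_0]$, where $Df_0=1$, and has derivative at most $1/2$ in absolute value. So $f$ is a $C^\infty$ Lorenz map of exponent $1$.

Put $h_k(x)=x-\sum_{j\geq k}\chi_j(x)$. Then $|h_k(x)-x|\leq a_k/7$, and $h_k(x)=x$ for $x\geq3a_k/4$. We claim that
\begin{equation}\label{eq:ren}
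f^{2^k}(x)=h_k(x)-a_k\qquad\text{for }x\in(0,2a_k].
\end{equation}
This holds for $k=0$. Assume it for $k$, take $x\in(0,2a_{k+1}]$ and put $y=h_k(x)$. Since $x\leq a_k/4$, we have $y=h_{k+1}(x)-a_{k+1}$, and so $|y|\leq a_k/4$. Thus $f^{2^k}(x)=-(a_k-y)$, where $a_k-y\in[3a_k/4,2a_k]$. As $f$ is odd,
$$
f^{2^{k+1}}(x)=-\bigl(h_k(a_k-y)-a_k\bigr)=y.
$$
This proves \eqref{eq:ren} for $k+1$.

Near $a_k/2$ we have $h_k(x)=x-\chi_k(x)$. By \eqref{eq:ren}, the map $f^{2^k}$ exchanges $a_k/2$ and $-a_k/2$, and its derivative at both points is $1-D\chi_k(a_k/2)\in(0,1)$. Hence $a_k/2$ is an attracting periodic point of period $2^{k+1}$. All nearby points share its itinerary, so it lies in a periodic homterval. By Lemma~\ref{lem:cyl}\eqref{cyl:1}, the periods of these homtervals are unbounded.
\end{proof}

\end{document}
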